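\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Cerny}{\v{C}ern\'{y}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FPNP}{\mathrm{FP}^{\mathrm{NP}}}
\newcommand{\FPNPlog}{\mathrm{FP}^{\mathrm{NP}[\log]}}
\newcommand{\PNP}{\mathrm{P}^{\mathrm{NP}}}
\newcommand{\PNPlog}{\mathrm{P}^{\mathrm{NP}[\log]}}

\title{Finding Short Words of Minimum Rank\\ in Finite Automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every deterministic finite automaton with $n$ states, synchronising or not, has a word of minimum rank of length $O(n^3/\log\log n)$, and that such a word can be computed in deterministic polynomial time. The published general bounds for the rank conjecture and for its special case, the \Cerny\ conjecture, are cubic. The proof shows that, in a strongly connected automaton, a rank that is linear in $n$ and not yet minimal can be lowered by attaching a word of length $n^{2-\Omega(1)}$ at one of the two ends. We also answer a question of Olschewski and Ummels: computing a shortest reset word is $\FPNP$-hard if and only if $\PNP=\PNPlog$.
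\end{abstract}

\section{Introduction}

The \emph{rank} of a word in a deterministic finite automaton is the number of states in which the automaton can be after reading the word from an unknown state. A word of rank one is a \emph{reset word}, and an automaton that has one is \emph{synchronising}. A word of minimum rank removes as much uncertainty about the current state as any input can. It is easy to find such a word by merging two states at a time. It is much harder to say how short it can be made.

The \emph{\Cerny\ conjecture} asserts that a synchronising automaton with $n$ states has a reset word of length at most $(n-1)^2$, which would match the examples in~\cite{Cerny}. The \emph{rank conjecture}, which goes back to Pin, asserts more generally that an automaton of minimum rank $\rho$ has a word of rank $\rho$ and length at most $(n-\rho)^2$; see \cite{KRV,Volkov}. Pin~\cite{Pin} and Frankl~\cite{Frankl} proved the bound $(n^3-n)/6$. For reset words, Szyku{\l}a~\cite{Szykula18} lowered the leading coefficient to about $0.1664$, and Shitov~\cite{Shitov} lowered it to about $0.1654$. The survey~\cite{Szykula26} lists the latter as the best known bound.

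In this paper, we show that every automaton has a word of minimum rank of length $O(n^3/\log\log n)$, regardless of the size of the alphabet.

There are two ways to lower the rank of a word $w$. One can append a word that merges two states in the image of $w$, or one can prepend a word whose image avoids all states that $w$ sends to some given state. The second idea is due to Trahtman~\cite{Trahtman}, and it is used for single states in \cite{Szykula18,Shitov}. It has been observed that good bounds for avoiding several states at once would give a subcubic bound \cite{FSV,Szykula26}. We prove such bounds under an extra hypothesis that comes for free, namely that the first way is expensive. The main ingredient is that, under this hypothesis, every state in the image of a short word can be merged with another one in subquadratic time. Szyku{\l}a~\cite{Szykula26} has posed the corresponding problem for the empty word under the name \emph{compressing a state with another}.

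Our proof can be turned into a polynomial-time algorithm. No such algorithm is expected for \emph{shortest} words~\cite{Eppstein}. Olschewski and Ummels~\cite{OU} placed the computation of a shortest reset word between $\FPNPlog$ and $\FPNP$, and they asked whether it is hard for the larger class. We show that it is if and only if $\PNP=\PNPlog$.

\section{Preliminaries}

Throughout, $\A=\langle Q,\Sigma,\delta\rangle$ is a complete deterministic finite automaton with $n$ states, and logarithms are to base~$2$. We write $xw$ for the state reached from $x$ by the word $w$. For $X\subseteq Q$, we put $Xw=\{xw\mid x\in X\}$ and $Xw^{-1}=\{x\mid xw\in X\}$. The rank of $w$ is $|Qw|$, and $\rho$ denotes the minimum rank of a word. The \emph{fibres} of $w$ are the sets $\{x\}w^{-1}$ with $x\in Qw$. We say that $w$ \emph{avoids} $X$ if $Qw\cap X=\emptyset$.

The \emph{distance} $d(x,y)$ is the length of a shortest word $w$ with $xw=yw$, and it is $\infty$ if there is no such word. (It need not satisfy the triangle inequality.) A finite distance is less than $n^2/2$, and
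\begin{equation}\label{eq:lip}
d(xw,yw)\ge d(x,y)-|w|.
\end{equation}
A set is \emph{$T$-separated} if any two distinct states in it have distance greater than $T$. For $K\ge1$, a \emph{$(K,T)$-set} is a $T$-separated set $S$ with $|S|\ge n/K$ and $|S|>\rho$. Among more than $\rho$ states there are two at finite distance. Hence, a $(K,T)$-set can only exist if $T<n^2/2$.

If $\A$ is strongly connected, we fix for all states $x,z$ a word $u(x,z)$ of length less than $n$ that takes $x$ to $z$. A \emph{random transport} is the word $u(x,z)$ where the \emph{source} $x$ and the \emph{target} $z$ are chosen independently and uniformly from $Q$.

The following lemma is an instance of the well-known argument with ascending chains of subspaces; compare \cite{Kari,BS}.

\begin{lemma}\label{lem:linear}
Let $w$ be a word and $L\ge0$. If any two states in the same fibre of $w$ have distance at most $L$, and $Qw$ is $(L+n)$-separated, then $w$ has minimum rank.
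\end{lemma}

\begin{proof}
Let $R=Qw$. For a word $u$, let $\chi_u\in\mathbb{R}^Q$ be the sum of the unit vectors of the states $xu$, $x\in R$. If $|u|<n$, then these $|R|$ states have pairwise distance greater than $L$ by~\eqref{eq:lip}. Thus, each of the $|R|$ fibres of $w$ contains exactly one of them. In particular, $\chi_u$ lies in the space $H$ of all vectors that have the same sum on every fibre.

Let $V_i$ be the span of $\{\chi_u\mid |u|\le i\}$. The letters act linearly on these vectors, so the chain $V_0\subseteq V_1\subseteq\cdots$ is constant as soon as two consecutive terms agree. Hence, every $\chi_u$ lies in $V_{n-1}\subseteq H$. It follows that, for every word $u$, the set $Ru$ meets all fibres of $w$, and so $|Qu|\ge|R|$.
\end{proof}

\section{Isolated States}

In this section, we show that a large separated set prevents short words from isolating a state. Let
\[
J=\lceil\log(4n^3)\rceil\qquad\text{and}\qquad\Lambda=300J^3 .
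\]

\begin{theorem}\label{thm:isolated}
Let $\A$ be strongly connected, $n\ge4$, $s\ge2n$ and $T=\Lambda(Kn^6s)^{1/4}$. Assume that there exists a $(K,T)$-set. Then, for every word $v$ with $|v|\le s$ and every $q\in Qv$, there exists $q'\in Qv\setminus\{q\}$ with $d(q,q')\le T$.
\end{theorem}

The idea is the following. By prepending a word that isolates a state, we can delete from an image all states near a chosen one. Repeating this produces a separated image, and Lemma~\ref{lem:linear} applies if no two distant states have been merged on the way. The resulting word is far too long for \eqref{eq:lip} to guarantee this. However, a pair whose distance drops by $L$ must pass through $L$ different pairs, and we show that this is very unlikely for a suitable random word.

\begin{proof}
Let $S$ be a $(K,T)$-set. Towards a contradiction, assume that $|v|\le s$, $q\in Qv$, and $d(q,q')>T$ for all $q'\in Qv\setminus\{q\}$. We put
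\[
\gamma=(Kn^6s)^{1/4},\qquad L=\lceil200J^2\gamma\rceil,\qquad T_j=(J+3-j)L\quad(0\le j\le J).
\]
From $T<n^2/2$ and $n\ge4$ we get $s<\gamma<n^2$, $\gamma\ge3n$ and $J\ge8$. Consequently, $3L\le T_j\le T-n$ for all $j$.

\paragraph{The random word.}
A \emph{step} is a word drawn as follows. First, we draw a \emph{base word}. With probability $n/s\le1/2$ it is $v\,u(q,z)$ for a uniformly random state $z$, and otherwise it is a random transport. Then we toss a fair coin and either keep the base word whole or replace it by a uniformly random prefix of it. A step has length less than $2s$ and expected length at most $3n$. Given the base word, each of its prefixes is chosen with probability at least $1/(4s)$. Hence, for a step $b$ and every set $\Pi$ of words,
\begin{equation}\label{eq:prefix}
\E[\text{number of prefixes of $b$ that lie in $\Pi$}]\le4s\cdot\Pr[b\in\Pi].
\end{equation}
We draw an infinite sequence of independent steps and write $W_m$ for the concatenation of the first $m$ of them.

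A word $w$ is \emph{$j$-good} if there are no states $x,y$, no integer $a$ with $L\le a\le T_j$, and no prefixes $w_1,w_2$ of $w$ with $|w_1|<|w_2|$ such that
\begin{equation}\label{eq:descent}
d(xw_1,yw_1)>a\qquad\text{and}\qquad d(xw_2,yw_2)\le a-L .
\end{equation}
Prefixes of $j$-good words are $j$-good. Taking $a=L$, we see that a $j$-good word merges no two states at distance greater than $L$.

\begin{claim}
For $0\le j\le J$, the word $W_{2^j}$ is $j$-good with probability at least $1-n^{-2}$.
\end{claim}

We prove the claim by induction on $j$. Parts 1 and 2 below derive two consequences of it for smaller indices, Parts 3--5 carry out the induction, and Part~6 yields the contradiction.

\paragraph{1. Images have few nearby states.}
Assume that the claim holds for $i$. Let $N=2^i$ and $a\le T_i-L$. For a word $w$, define
\[
Y(x,w)=\{z\in Qw\mid 0<d(xw,z)\le a\}.
\]
Let $D(w)=\sum_{x\in Q}|Y(x,w)|$ if $w$ is $i$-good, and $D(w)=0$ otherwise. We show that
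\begin{equation}\label{eq:degree}
\E[D(W_M)]\le 2sn/N\qquad\text{for some $M<N$.}
\end{equation}

Let $w$ be $i$-good and $b=v\,u(q,x)$. By~\eqref{eq:lip}, every $y\in Qb\setminus\{x\}$ satisfies $d(x,y)>T-n\ge T_i$, and therefore $d(xw,yw)>T_i-L\ge a$. Hence, $Qbw\subseteq Qw\setminus Y(x,w)$. For each $x$, a step is drawn as the whole word $v\,u(q,x)$ with probability $1/(2s)$, and prepending any other step does not increase the rank. Since $W_{M+1}$ has the same distribution as an independent step followed by $W_M$, we obtain
\[
\E|QW_M|-\E|QW_{M+1}|\ge\frac{\E[D(W_M)]}{2s}.
\]
The left-hand sides for $M=0,\dots,N-1$ sum to at most $n$, which proves~\eqref{eq:degree}.

\paragraph{2. States in large fibres are rarely visited.}
Assume that the claim holds for $i$ and $i+1$. Let $N=2^i$, $M<N$ and $h>0$. We call a state \emph{heavy} if, with probability at least $1/8$, it lies in a fibre of $W_M$ with more than $h$ elements. Let $G(y)$ be the expected number of nonempty prefixes $w$ of $W_N$ for which $yw$ is heavy. We show that
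\begin{equation}\label{eq:green}
\sum_{y\in Q}G(y)\le 500Kn^2\max\{N,n\}/h .
\end{equation}
We may assume that $h<n$, since otherwise no state is heavy.

First, an $L$-separated set $X$ contains at most $16n/h$ heavy states. Indeed, if $W_M$ is $i$-good, then it is injective on $X$, so at most $n/h$ states of $X$ lie in fibres with more than $h$ elements. On the other hand, for each heavy state, the probability that $W_M$ is $i$-good and the state lies in such a fibre is at least $1/8-n^{-2}\ge1/16$.

Now let $Z$ be the number of pairs $(x,w)$ such that $x\in S$, the word $w$ is a nonempty prefix of $W_{2N}$, and $xw$ is heavy. If $W_{2N}$ is $(i+1)$-good, then each of its prefixes maps $S$ injectively to an $L$-separated set (take $a=2L$). Hence,
\[
\E[Z]\le\frac{16n}{h}\cdot6nN+n^{-2}\cdot n\cdot4sN\le\frac{100n^2N}{h}.
\]
For a lower bound, say that the $m$th step \emph{picks up} $x\in S$ if it is drawn as a whole transport with source $xW_{m-1}$. Whatever the earlier steps were, this has probability at least $1/(4n)$. So $x$ is picked up within the first $N$ steps with probability at least $1-e^{-N/(4n)}\ge\frac15\min\{1,N/n\}$. After the first step that picks it up, its position is uniform in $Q$, and the next $N$ steps are independent of this position. Therefore,
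\[
\E[Z]\ge\frac nK\cdot\frac15\min\Bigl\{1,\frac Nn\Bigr\}\cdot\frac1n\sum_{y\in Q}G(y).
\]
Comparing the two bounds gives~\eqref{eq:green}.

\paragraph{3. A small set of exceptional pairs.}
For $j\le1$, the claim follows from~\eqref{eq:lip} because $|W_2|<4s<L$. Let $j\ge2$, assume the claim for all smaller indices, and fix an integer $a$ with $L\le a\le T_j$.

An ordered pair $(x,y)$ is \emph{close} if $0<d(x,y)\le a$. We follow a close pair letter by letter along the random word, and we say that it is \emph{alive} as long as all pairs that it has visited are close. The \emph{type} of a close pair is the largest $i\in\{1,\dots,j-2\}$ such that the pair is alive after $2^i$ steps with probability greater than $1/2$. If there is no such $i$, the type is~$0$.

For each type $i$, with $N=2^i$, we define a set $F_i$ of at most $230\gamma$ pairs of type $i$ such that the set $P_i$ of the remaining pairs of type $i$ has the following property.
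\begin{quote}
$(*)$\quad Starting from any pair in $P_i$, the expected number of letters of $W_N$ after which the current pair lies in $P_i$ is at most $\gamma$.
\end{quote}
If $3nN\le\gamma$, then $F_i=\emptyset$ will do. This case includes $i=0$.

Otherwise, choose $M$ as in~\eqref{eq:degree}, which is possible since $a\le T_j\le T_i-L$. Apply Part~2 with this $M$ and with $h=10\gamma N/(sn)$. Let $F_i$ consist of all pairs $(x,y)$ of type $i$ such that $y$ is not heavy or $G(y)>\gamma$. Then $(*)$ holds by the definition of $G$, and it remains to bound $|F_i|$.

Suppose that $(x,y)$ has type $i$ and $y$ is not heavy. With probability at least $\frac12-\frac18-n^{-2}\ge\frac14$, the following three events all occur: $yW_M\in Y(x,W_M)$, the fibre of $y$ has at most $h$ elements, and $W_M$ is $i$-good. For any outcome of $W_M$, they occur for at most $h\cdot D(W_M)$ pairs. So the number of pairs of this kind is at most
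\[
4h\cdot\frac{2sn}{N}=80\gamma .
\]
Next, $3nN>\gamma$ and $\gamma<n^2$ imply $\max\{N,n\}\le3n^2N/\gamma$. By~\eqref{eq:green}, the number of pairs $(x,y)$ with $G(y)>\gamma$ is at most
\[
\frac n\gamma\cdot\frac{500Kn^2}{h}\cdot\frac{3n^2N}{\gamma}=\frac{150Kn^6s}{\gamma^3}=150\gamma .
\]
Thus $|F_i|\le230\gamma$, and the set $F=\bigcup_iF_i$ has at most $230J\gamma$ elements.

\paragraph{4. Little time is spent outside $F$.}
Start from any close pair. Let $X$ be the number of letters of $W_{2^j}$ after which the pair is alive and outside $F$. We show that $\E[X]\le25J\gamma$.

Fix a type $i$, and let $N=2^i$. For $m=0,1,\dots,2^j$ in turn, we say that a \emph{trial} starts at $m$ if, after $m$ steps, the pair is alive and in $P_i$, and no trial has started at any $m'$ with $m-N<m'<m$. This trial covers the steps $m+1,\dots,m+N$.

The expected number of trials is at most $5$. For $i=j-2$, this holds because $2^j=4N$. For $i<j-2$, a pair of type $i$ is alive after $2N$ steps with probability at most $1/2$. Hence, there are more than $2l$ trials with probability at most $2^{-l}$, and their expected number is at most~$4$.

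We count the visits to $P_i$ that the pair makes while alive. By $(*)$, each trial contributes at most $\gamma$ visits in expectation. Whether a step is covered is determined by the earlier steps. If it is not covered, then by~\eqref{eq:prefix} its expected contribution is at most $4s$ times the probability that the pair is alive and in $P_i$ at its end, and in that event a new trial starts. The expected number of visits to $P_i$ is therefore at most $5(\gamma+4s)\le25\gamma$. Summing over the at most $J$ types proves the bound on $\E[X]$.

\paragraph{5. The induction step.}
For every close starting pair, we have $\Pr[X>50J\gamma]\le1/2$, and a single step adds less than $2\gamma$ to $X$. By restarting at the end of the step in which the count first exceeds $50J\gamma$, we obtain $\Pr[X>52lJ\gamma]\le2^{-l}$ for all $l\ge1$. We take $l=3J$. Except with probability at most $2^{-3J}\le1/(64n^9)$, the number of different pairs visited while alive during $2^j$ steps is at most
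\begin{equation}\label{eq:range}
1+|F|+156J^2\gamma<L-2s .
\end{equation}

Now suppose that $W_{2^j}$ is not $j$-good, and choose a witness~\eqref{eq:descent} for which $|w_2|-|w_1|$ is minimal. Strictly between $w_1$ and $w_2$, the distance lies in the interval $(a-L,a]$, so the pair is close. Let $m$ be minimal with $|W_m|>|w_1|$. By~\eqref{eq:lip}, the word $W_m$ is shorter than $w_2$, and $d(xW_m,yW_m)>a-2s$. Since the distance drops by at most one per letter, the pair $(xW_m,yW_m)$ visits at least $L-2s$ different pairs while alive, in violation of~\eqref{eq:range}.

The steps after the $m$th are independent of $W_m$. So, for fixed $x,y,a,m$, this event has probability at most $1/(64n^9)$. There are at most $n^2\cdot n^2\cdot8n^3$ choices for $x,y,a,m$, and the claim follows.

\paragraph{6. The contradiction.}
We apply Part~1 with $i=J$ and $a=2L$. It yields $M<2^J$ with $\E[D(W_M)]\le2sn/2^J\le1/2$. With probability at least $1-\frac12-n^{-2}>0$, the word $w=W_M$ is $J$-good and satisfies $D(w)=0$. Then states in the same fibre of $w$ have distance at most $L$, and $Qw$ is $2L$-separated. Since $L\ge n$, Lemma~\ref{lem:linear} shows that $w$ has rank $\rho$. But $w$ is injective on $S$, and $|S|>\rho$.
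\end{proof}

\section{Words of Minimum Rank}

We first show that, in the presence of a large separated set, a set of states is easy to avoid if it can be merged quickly with a state outside it. The proof weighs mergeable sets by the probability of hitting them, in the spirit of Friedman~\cite{Friedman}. Let $U_i$ denote a concatenation of $i$ independent random transports.

\begin{lemma}\label{lem:avoid}
Let $\A$ be strongly connected with a $(K,T)$-set, and let $1\le t\le n^2$ satisfy $6n\sqrt{Kt}\le T$. Let $B\subseteq Q$ and $z\in Q\setminus B$, and let $g$ be a word with $|g|\le t$ and $(B\cup\{z\})g=\{z\}$. Then there exist $i,j\ge0$ such that
\[
in+j|g|\le6n\sqrt{Kt}\qquad\text{and}\qquad\E\bigl|B(U_ig^j)^{-1}\bigr|<1 .
\]
In particular, some word of length at most $6n\sqrt{Kt}$ avoids $B$.
\end{lemma}

\begin{proof}
Let $S$ be a $(K,T)$-set, $m=\lceil\sqrt{Kt}\,\rceil$ and $k=\lceil3n\sqrt{K/t}\,\rceil$. Then $mk\ge3Kn$ and $mn+kt\le6n\sqrt{Kt}\le T$. Since $T<n^2/2$, we also have $m<n/2$.

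Put $B_j=B(g^j)^{-1}$. Every power $g^{j'}$ with $j'>j$ sends $B_j$ to the state $z$, which is not in $B$. Hence, $B_0,\dots,B_{k-1}$ are pairwise disjoint, and $g^k$ sends their union $C$ to $z$. Since $|U_mg^k|\le T$, at most one state $x\in S$ satisfies $xU_m\in C$.

Fix $x\in S$ and $l\in\{1,\dots,m\}$. With probability $(1-1/n)^{l-1}/n\ge1/(2n)$, the $l$th transport of $U_m$ is the first one whose source is the current position of $x$. Given this event, the position after that transport is uniform and independent of the remaining $m-l$ transports. Therefore,
\[
1\ge\sum_{x\in S}\Pr[xU_m\in C]\ge\frac nK\cdot\frac1{2n}\cdot\frac1n\sum_{i=0}^{m-1}\sum_{j=0}^{k-1}\E\bigl|B_jU_i^{-1}\bigr| .
\]
The double sum is thus at most $2Kn<mk$, so one of its terms is less than~$1$. For these $i$ and $j$, some outcome of $U_ig^j$ avoids $B$.
\end{proof}

Theorem~\ref{thm:isolated} supplies the state $z$ that Lemma~\ref{lem:avoid} requires. Together, they allow us to avoid the states of a small fibre one after the other.

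\begin{theorem}\label{thm:step}
There is a constant $c$ with the following property. Let $\A$ be strongly connected, let $K$ be a positive integer, and let $w$ be a word whose rank is greater than $\rho$ and at least $n/K$. Then there exists a word $u$ with
\[
|u|\le cK^2\,n^{2-8^{-K}}\log^2n
\]
such that $wu$ or $uw$ has smaller rank than $w$.
\end{theorem}

\begin{proof}
By choosing $c$ large enough, we may assume that $n\ge4$. Put
\[
\mu=10K\sqrt\Lambda,\qquad \xi_k=\mu^{8/7}(2/n)^{8^{-k}},\qquad s_k=n^2\xi_k .
\]
The numbers $s_k$ increase with $k$, and we have $s_0\ge2n$ and $\xi_{k+1}=\mu\,\xi_k^{1/8}$. Since $\mu^{8/7}=O(K^2\log^2n)$, it suffices to find a suitable word $u$ with $|u|\le s_K$.

If $Qw$ is not $s_K$-separated, we append a shortest word that merges two of its states. Otherwise, $Qw$ is a $(K,s_K)$-set, and in particular $\xi_K<1/2$. A smallest fibre $\{p_1,\dots,p_l\}$ of $w$ has $l\le K$ elements. For $k=0,\dots,l$, we construct a word $v_k$ of length at most $s_k$ that avoids $\{p_1,\dots,p_k\}$. Then $u=v_l$ is as required, because $Quw\subseteq Qw\setminus\{p_1w\}$.

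Let $v_0$ be the empty word. Given $v_k$ with $k<l$, put $p=p_{k+1}$. If $p\notin Qv_k$, we take $v_{k+1}=v_k$. Otherwise, let
\[
t=2\Lambda(Kn^6s_k)^{1/4}=2\Lambda(K\xi_k)^{1/4}n^2 .
\]
We have $t\le\xi_{k+1}^2n^2\le s_K$, so $Qw$ is also a $(K,t/2)$-set. By Theorem~\ref{thm:isolated}, there exist a state $p'\in Qv_k\setminus\{p\}$ and a word $e$ of length at most $t/2$ with $pe=p'e$. Choose $z$ with $zv_k=p'$, and define
\begin{equation}\label{eq:g}
B=\{p\}v_k^{-1},\qquad g=v_k\,e\,u(pe,z).
\end{equation}
Then $z\notin B$, $(B\cup\{z\})g=\{z\}$, and $|g|\le s_k+t/2+n\le t$. Moreover,
\[
6n\sqrt{Kt}=6\sqrt{2\Lambda}\,K^{5/8}\xi_k^{1/8}n^2\le0.9\,s_{k+1}\le s_K .
\]
By Lemma~\ref{lem:avoid}, some word $y$ of length at most $0.9\,s_{k+1}$ avoids $B$. Let $v_{k+1}=yv_k$. This word avoids $p$, and it avoids $p_1,\dots,p_k$ because $Qyv_k\subseteq Qv_k$. Finally, $s_k\le s_{k+1}/\mu\le0.1\,s_{k+1}$, so $|v_{k+1}|\le s_{k+1}$.
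\end{proof}

\begin{remark}
Iterating Theorem~\ref{thm:step} for a fixed $K$ gives the following. For every $\varepsilon>0$ there is $\eta>0$ such that every strongly connected automaton has a word of rank at most $\max\{\rho,\varepsilon n\}$ and length $O(n^{3-\eta})$.
\end{remark}

\begin{theorem}\label{thm:main}
Every automaton with $n$ states has a word of minimum rank of length at most
\[
(2+o(1))\,\frac{n^3}{\log\log n}.
\]
In particular, every synchronising automaton has a reset word of at most this length.
\end{theorem}

\begin{proof}
Fix a positive integer $K$, and assume first that $\A$ is strongly connected. We start with the empty word and lower its rank until it equals $\rho$. While the rank is at least $n/K$, we use Theorem~\ref{thm:step}. Afterwards, we append words of length less than $n^2/2$, each of which merges two states of the current image. The total length is at most
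\[
f_K(n)=cK^2n^{3-8^{-K}}\log^2n+\frac{n^3}{2K}.
\]

For an arbitrary automaton, let $Q_1,\dots,Q_l$ be the strongly connected components that no transition leaves. Every state can be sent into their union by a word of length less than $n$. Treating the states one after the other, we get a word of length less than $n^2$ that sends all of $Q$ there. For each $i$, we then append a word of length at most $f_K(|Q_i|)$ that has minimum rank in the automaton on $Q_i$. Any two distinct states in the final image are at infinite distance, so the resulting word has minimum rank. Since $f_K(n)/n$ is increasing, its length is at most $n^2+f_K(n)$.

For large $n$, let $K=\lfloor\frac14\log\log n\rfloor$. Then $8^{-K}\ge(\log n)^{-3/4}$, and so
\[
n^{3-8^{-K}}\le n^3\,2^{-(\log n)^{1/4}} .
\]
Hence, the term $n^3/(2K)$ dominates, and the bound follows.
\end{proof}

\section{Search Problems}

We now turn to the task of computing the words in question. The random word in the proof of Theorem~\ref{thm:isolated} serves only the analysis and never has to be constructed.

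\begin{theorem}\label{thm:algorithm}
A word of minimum rank that obeys the bound of Theorem~\ref{thm:main} can be computed in deterministic polynomial time.
\end{theorem}

\begin{proof}
The reduction to strongly connected automata in the proof of Theorem~\ref{thm:main} takes polynomial time. For a strongly connected automaton, consider the following algorithm.

\begin{quote}
\begin{tabbing}
\hspace*{1.3em}\=\hspace{1.3em}\=\hspace{1.3em}\=\hspace{1.3em}\=\kill
$w:=\epsilon$\\
\textbf{while} $Qw$ contains two distinct states at finite distance \textbf{do}\\
\>$u:={}$a shortest word that merges two states of $Qw$\\
\>$v:=\epsilon$\\
\>\textbf{for each} state $p$ of a fixed smallest fibre of $w$ \textbf{do}\\
\>\>\textbf{if} $p\in Qv$ \textbf{then}\\
\>\>\>$e:={}$a shortest word that merges $p$ with another state of $Qv$\\
\>\>\>define $B$ and $g$ from $v$ and $e$ as in~\eqref{eq:g}\\
\>\>\>minimise $in+j|g|$ subject to $in+j|g|\le n^2$ and $\E|B(U_ig^j)^{-1}|<1$\\
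\>\>\>$v:=yv$, where $y$ is an outcome of $U_ig^j$ that avoids $B$\\
\>\textbf{if} all these choices were possible and $|v|<|u|$ \textbf{then} $w:=vw$ \textbf{else} $w:=wu$\\
\textbf{return} $w$
\end{tabbing}
\end{quote}

The inner loop is abandoned as soon as one of its choices is impossible. Every round of the outer loop lowers the rank of $w$ and adds fewer than $n^2/2$ letters. If the rank is at least $n/K$ and $|u|>s_K$, then the proof of Theorem~\ref{thm:step} shows that all choices are possible and that $|v|\le s_K$. So the output has length at most $f_K(n)$ for every $K$.

Shortest merging words are found by breadth-first search on pairs of states. Let $P$ be the average of the transition matrices of the $n^2$ words $u(x,z)$. For every $X\subseteq Q$, we have $\E|XU_i^{-1}|=\mathbf1^{\mathsf T}P^i\mathbf1_X$, which can be computed exactly in polynomial time for $i\le n$. If this number is less than~$1$ and $i\ge1$, then some word $u(x,z)$ yields a set $X'=Xu(x,z)^{-1}$ with $\E|X'U_{i-1}^{-1}|<1$. Starting from $X=B(g^j)^{-1}$, we can thus fix the transports of $y$ one by one, from the last to the first.
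\end{proof}

Finally, we consider shortest reset words. The problem of computing one is \emph{$\FPNP$-hard} if, for every total function $\varphi\in\FPNP$, there are polynomial-time computable functions $f$ and $g$ with the following property: for every input $x$, the automaton $f(x)$ is synchronising, and $g(x,w)=\varphi(x)$ for every shortest reset word $w$ for $f(x)$. The argument below follows the pattern that Chen and Toda~\cite{ChenToda} used for problems of selecting maximal solutions.

\begin{theorem}\label{thm:fpnp}
The problem of computing a shortest reset word is $\FPNP$-hard if and only if $\PNP=\PNPlog$.
\end{theorem}

\begin{proof}
($\Rightarrow$) Let $\varphi$ be the characteristic function of a language in $\PNP$, and let $f$ and $g$ be as above. Binary search finds the length $l$ of a shortest reset word for $f(x)$ with logarithmically many queries~\cite{OU}. One further query determines whether $f(x)$ has a reset word $w$ of length $l$ with $g(x,w)=1$. The answer is $\varphi(x)$.

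($\Leftarrow$) Let $\varphi\in\FPNP$. By assumption, the length and each bit of $\varphi(x)$ can be decided with logarithmically many queries. We list all queries that can occur in these computations. This yields, in polynomial time, CNF formulae $\psi_1,\dots,\psi_m$ such that $\varphi(x)$ can be computed in polynomial time once we know which of them are satisfiable.

For a formula $\psi_i$ over the variables $X_1,\dots,X_k$, we use the automaton $\A_i$ of Eppstein~\cite{Eppstein}. It has a sink and a state $(C,j)$ for each clause $C$ and each $j\in\{1,\dots,k+1\}$. The letter $b\in\{0,1\}$ sends $(C,j)$ to the sink if $j=k+1$ or if setting $X_j=b$ satisfies $C$. Otherwise, it sends $(C,j)$ to $(C,j+1)$. This automaton is synchronising, and it has a reset word of length at most $k$ if and only if $\psi_i$ is satisfiable.

Let $f(x)$ be the union of $\A_1,\dots,\A_m$ with their sinks identified and their alphabets made disjoint, where the letters of $\A_i$ fix the states of all other $\A_j$. A word resets $f(x)$ if and only if, for every $i$, its projection to the alphabet of $\A_i$ resets $\A_i$. Hence, the projections of a shortest reset word are themselves shortest reset words, and their lengths reveal which formulae are satisfiable.
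\end{proof}

\section{Conclusion}

We have shown that every finite automaton has a word of minimum rank of length $O(n^3/\log\log n)$, and that such a word can be found in polynomial time. We have also shown that computing a shortest reset word is not $\FPNP$-hard unless $\PNP=\PNPlog$.

The \Cerny\ conjecture and the rank conjecture remain open, and we have not obtained a bound of the form $n^{3-\Omega(1)}$. The loss occurs in Theorem~\ref{thm:step}: each additional state that we avoid replaces the saving over $n^2$ by roughly its eighth root, so we can only handle fibres with $O(\log\log n)$ states. A polynomial saving for fibres of polynomial size would lower the exponent~$3$.

\end{document}
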